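\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\head}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\title{Finiteness of isolated singularities\\ on symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\head{Introduction}

By a {\em symplectic variety} we mean a compact connected normal K\"ahler space whose smooth locus carries a closed non-degenerate holomorphic 2-form $\sigma$ that extends holomorphically to a resolution ([Be], [Na 1]). As germs, isolated symplectic singularities are plentiful. In every even dimension $\geq 4$ there are infinitely many, even among those with trivial local fundamental group ([B+], [Na 3]), and they have not been classified. In dimension 2, however, only finitely many of the Du Val singularities fit on a K3 surface. We show that the same happens in all dimensions.
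\medskip

{\bf Theorem}. {\em For each $n$ there are a finite set ${\cal L}_n$ of analytic germs and an integer $k_n$ with the following property. A symplectic variety $X$ of dimension $2n$ has at most $k_n$ isolated singular points, and its germ at each of them belongs to ${\cal L}_n$.}
\medskip

Nothing is assumed about the other singularities of $X$, its Betti numbers, the degree of a polarization, or the existence of a crepant resolution. In particular, all but finitely many members of the infinite series mentioned above lie on no symplectic variety. The theorem also bounds the flopping contractions to isolated singular points.
\medskip

{\bf Corollary}. {\em Fix $n\geq 2$. Consider projective birational morphisms $f:Y\to X$ of $2n$-dimensional symplectic varieties, and isolated singular points $x\in X$. The germs of $f$ along $f^{-1}(x)$ fall into finitely many analytic types.}
\medskip

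{\em Proof of Corollary}. The map $f$ is crepant, and $x$ is terminal by [Na 1, Corollary 1]. Hence $f$ is small near $x$, so it is determined there by a class in the local analytic divisor class group. As we shall see, $(X,x)$ is the vertex of one of finitely many affine cones $C$ with canonical singularities. The local class group equals $\mathrm{Cl}(C)$ by [Fl], and $C$ has only finitely many small projective modifications by [BCHM]. Q.E.D.
\medskip

Let us explain the proof of Theorem. By Xu--Zhuang [XZ] and Odaka [Od], who extend [NO], an isolated singular point $x$ of a projective symplectic variety is isomorphic to the vertex of a hyperk\"ahler cone $C_x$. To such a cone $C$ we attach a number $\delta(C)$, its {\em defect}. It is the integral of $\det(1-h)$ over the Brownian loops in $C$, where $h\in Sp(n)$ is the holonomy of the loop. For an isolated quotient singularity it is the usual Riemann--Roch correction
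$$\delta(\C^{2n}/G)=\frac1{|G|}\sum_{g\neq 1}\frac1{\det(1-g)}.$$
We prove one global and one local statement about it.
\medskip

{\bf Theorem A}. {\em For a projective symplectic variety $X$ of dimension $2n$,
$$\sum_x\delta(C_x)\ \leq\ \chi({\cal O}_X)\ \leq\ 2^{2n-1},$$
where $x$ runs over the isolated singular points.}
\medskip

{\bf Theorem B}. {\em Every hyperk\"ahler cone $C$ with an isolated singularity has $0<\delta(C)<\infty$. For given $n$ and $M$, only finitely many such cones of dimension $2n$ satisfy $\delta(C)\leq M$.}
\medskip

Together they give Theorem for projective $X$: the cones $C_x$ belong to a finite set, on which $\delta$ has a positive minimum. An arbitrary $X$ has arbitrarily small locally trivial deformations which are projective ([BGL, Theorem B]). They have the same isolated singularities as $X$. They are also symplectic, because $\sigma$ extends to nearby fibers of a simultaneous resolution and $\sigma^n$ remains nowhere zero. So Theorem follows in general.

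Theorem A (\S 4) comes from the heat equation formula for $\chi({\cal O}_X)$ and the inequality $\det(1-h)\geq0$. The main work is Theorem B. In \S 2 we show that the Hilbert series of $C$ differs from a polynomial in $1/s$ by an error controlled by $\delta(C)$. In \S 3 we show that this is impossible when the volume of $C$ is very small. For such a cone the functions of low degree do not have full transcendence degree, and the Hilbert function changes its growth abruptly when a new independent function appears.
\medskip

{\bf Remark}. The closest earlier result is due to Fu and Menet [FM]. They bound the number of singular points and the orders of the local groups on four-dimensional primitively symplectic orbifolds, using orbifold Riemann--Roch. Boundedness of the varieties themselves is known for primitive symplectic varieties with a Lagrangian fibration ([E+]). Positivity of Todd classes of hyperk\"ahler manifolds was proved by Jiang [Ji] by another method. Our technique borrows from the probabilistic proof of the index theorem [Bis], from analysis on cones [Ch], and from Okounkov bodies [LM]. Lemma (2.1) is akin to the superconformal index of [BD]. We do not treat non-isolated singularities, and the proof does not produce ${\cal L}_n$ explicitly.

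\head{\S 1. the defect}

A {\em cone} will mean a conical symplectic variety $C=\mathrm{Spec}\,R$, $R=\bigoplus_{d\geq0}R_d$, of dimension $2n$, whose singular locus is the vertex $o$, together with a hyperk\"ahler metric $dr^2+r^2g_S$ on $C^*=C\setminus\{o\}=\R_{>0}\times S$. We require that $S$ is compact and that $R_d$ is the space of holomorphic functions which are homogeneous of degree $d$ in $r$. The form $\sigma$ is parallel and has weight 2. The graded variety determines the metric up to an automorphism ([NS]). We put
$$\Omega=\sigma^n,\qquad \nu(C)=\vol(S)/\vol(S^{4n-1}).$$
The measure $|\Omega|^2$ is a constant multiple of the Riemannian one. The link $S$ is Einstein with the Ricci curvature of the unit sphere. Let $\xi=I(r\partial_r)$ be the Reeb field and $\eta$ the dual 1-form on $S$. See [BG] for these notions.

The result of [XZ] and [Od] is that both steps of the stable degeneration of an algebraic symplectic singularity are trivial, and that the resulting Ricci-flat cone is hyperk\"ahler. For an isolated singularity it is a cone in our sense. The degrees are integers because $\xi$ is part of an $Sp(1)$-action.
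\medskip

All Laplacians below are non-negative, and we take their Friedrichs extensions. Let $N$ be a Riemannian manifold, not necessarily complete, with heat kernel $p_t$. Let $\mathbf P_{y,t}$ be the law of the Brownian bridge from $y$ to $y$ in time $t$, and put
$$\mu^N_t=\int_Np_t(y,y)\,\mathbf P_{y,t}\,dy .$$
For an open subset $N'$, the measure $\mu^{N'}_t$ is the restriction of $\mu^N_t$ to the loops contained in $N'$. For a Hermitian bundle with a unitary connection and a smooth function $W\geq0$, the Feynman--Kac formula (cf. [G\"u]) reads
$$\operatorname{Tr}e^{-t(\nabla^*\nabla+W)}=\int \operatorname{tr}(h^{-1})\,e^{-\int_0^tW}d\mu^N_t .$$
Here $h$ is the holonomy of the loop. The formula holds whenever the corresponding scalar trace is finite.

Suppose that the bundle $E$ has rank $2n$ and carries a parallel symplectic form. Then $h$ has eigenvalues $e^{\pm i\theta_1},\dots,e^{\pm i\theta_n}$. Let $e_j(h)\geq0$ be the $j$-th elementary symmetric function of the $n$ numbers $|1-e^{i\theta_k}|^2$. The power sums of these numbers are $\frac12\operatorname{tr}((1-h)^*(1-h))^k$. Hence $e_j(h)=\tilde e_j(1-h)$ for a real homogeneous polynomial $\tilde e_j$ of degree $2j$. With $c(u)=4\sinh^2(u/2)$ we have
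\begin{equation}
\sum_q(-1)^qe^{-u(q-n)}\operatorname{tr}(\wedge^qh)=e^{nu}\det(1-e^{-u}h)=\sum_{j=0}^nc(u)^{n-j}e_j(h).
\end{equation}
In particular $\det(1-h)=e_n(h)\geq0$. We put
$$T(N,t)=\int\det(1-h)\,d\mu^N_t\ \in[0,\infty].$$
When $\mu_t^N$ is finite, this is the supertrace $\Str e^{-t\nabla^*\nabla}$ on $\wedge E$. By positivity, {\em the sum of $T(N_i,t)$ over disjoint open subsets $N_i\subset N$ is at most $T(N,t)$}.

On a K\"ahler manifold with a parallel holomorphic symplectic form we take for $E$ the bundle of $(0,1)$-forms. Such a manifold is Ricci-flat, so $\nabla^*\nabla=2(\bar\partial+\bar\partial^*)^2$ on $\wedge E$. The {\em defect} of a cone is
$$\delta(C)=T(C^*,1).$$

The curvature of $C^*$ vanishes when $\partial_r$ or $\xi$ is inserted. Hence radial parallel transport identifies $E$ and its connection with the pull-back of $E|_S$, and
$$\nabla^*\nabla=-\partial_r^2-\frac{4n-1}r\partial_r+\frac1{r^2}\Delta_S,$$
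where $\Delta_S$ is the connection Laplacian of $\wedge E|_S$. We introduce
$$A=(\Delta_S+(2n-1)^2)^{1/2},\qquad B=-i\nabla_\xi .$$
These operators commute, since parallel transport along the Killing field $\xi$ preserves the connection. For $a>0$ the subordination formula gives
\begin{equation}
\frac{e^{-aA}}{2\sinh a}=\frac a{\sinh a}\int_0^\infty w(\tau)e^{-a^2/4\tau}e^{-\tau\Delta_S}d\tau,\qquad
w(\tau)=\frac{e^{-(2n-1)^2\tau}}{4\sqrt\pi\,\tau^{3/2}} .
\end{equation}

{\bf Lemma (1.1)}. {\em $\delta(C)=\int_0^\infty w(\tau)T(S,\tau)d\tau$, and $\delta(C)>0$.}
\medskip

{\em Proof}. By separation of variables, $\nabla^*\nabla+a^2r^2/4$ has the eigenvalues $a(2k+1+\lambda)$, where $k\geq0$ is an integer and $\lambda$ is an eigenvalue of $A$. Its heat supertrace at time 1 is therefore $\Str e^{-aA}/(2\sinh a)$. By Feynman--Kac and (2),
$$\int\det(1-h)\,e^{-\frac{a^2}4\int_0^1r^2}d\mu_1^{C^*}
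=\frac a{\sinh a}\int_0^\infty w(\tau)e^{-a^2/4\tau}T(S,\tau)d\tau .$$
Let $a\to0$ and use monotone convergence. This proves the formula.

As $\tau\to\infty$, $T(S,\tau)$ tends to the alternating count of parallel sections of $\wedge E$. This is the average of $\det(1-h)$ over the holonomy group $G$ of $C^*$. A cone over a compact manifold is flat or locally irreducible ([Ga]). In the flat case $C=\C^{2n}/G$, where $G\neq1$ acts freely on the sphere. Otherwise $G=Sp(n)$ by Berger's list. In both cases the average is positive. Q.E.D.

\head{\S 2. Hilbert series}

Let $C$ be a cone. We write $R_{\leq d}=\bigoplus_{k\leq d}R_k$ and
$$H(d)=\dim R_{\leq d},\qquad \Psi(s)=\sum_d\dim R_d\,e^{-sd}\quad(s>0).$$
Let $q$ denote the degree operator on $\wedge E$.
\medskip

{\bf Lemma (2.1)}. {\em Let $s,u>0$ and $a=(s+u)/2$. Then
$$e^{-ns}\Psi(s)=\frac1{2\sinh a}\Str\exp\Bigl(-aA-\frac{s-u}2B-u(q-n)\Bigr),$$
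and the supertrace converges absolutely.}
\medskip

{\em Proof}. Let ${\cal H}_\alpha$ be the space of harmonic sections of $\wedge E$ of the form $r^\alpha\phi$, with $\phi$ pulled back from $S$. It is zero for $2-4n<\alpha<0$. For $\alpha\geq0$ it is the eigenspace of $A$ with eigenvalue $\alpha+2n-1$. Let $Z=(r\partial_r-i\xi)/2$ be the holomorphic Euler field.

Take $\psi\in{\cal H}_\alpha$ with $\alpha\geq0$ and $B\psi=b\psi$. Since the metric is Ricci-flat,
$\nabla^*\nabla=2(\nabla^{0,1})^*\nabla^{0,1}=2(\nabla^{1,0})^*\nabla^{1,0}$. Integration by parts gives
$$\int_{r\leq1}|\nabla^{0,1}\psi|^2=\frac{\alpha-b}2\int_S|\psi|^2,\qquad
\int_{r\leq1}|\nabla^{1,0}\psi|^2=\frac{\alpha+b}2\int_S|\psi|^2 .$$
So $|b|\leq\alpha$, and $b=\alpha$ if and only if $\nabla^{0,1}\psi=0$. Absolute convergence follows from this inequality and Weyl's law.

Put ${\cal P}=\bigoplus_{k\geq0,\,\alpha\geq0}r^{2k}{\cal H}_\alpha$. We claim that ${\cal P}$ is stable under $\bar\partial$ and under the contraction $\iota$ with $\bar Z$. For $\psi$ as above, $\bar\partial\psi$ and $\bar\partial^*\psi$ lie in ${\cal H}_{\alpha-1}$, which is zero if $\alpha<1$. Since $\nabla(r\partial_r)$ is the identity, the Laplacians of $\bar\partial r^2\wedge\psi$ and $\iota\psi$ are constant multiples of $\bar\partial\psi$ and $\bar\partial^*\psi$ respectively. Moreover $\nabla^*\nabla(r^2\psi')=-(8n+4\alpha-4)\psi'$ for $\psi'\in{\cal H}_{\alpha-1}$. Hence $\bar\partial r^2\wedge\psi$ and $\iota\psi$ lie in ${\cal H}_{\alpha+1}+r^2{\cal H}_{\alpha-1}$. The claim follows by the Leibniz rule.

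The Lie derivatives $L_Z=\nabla_Z$ and $L_{\bar Z}=\nabla_{\bar Z}+q$ commute with $\bar\partial$ and $\iota$. They act on $r^{2k}\psi$ by
$$k+\frac{\alpha+b}2\qquad\mbox{and}\qquad k+\frac{\alpha-b}2+q .$$
Their joint eigenspaces in ${\cal P}$ are thus finite-dimensional complexes. As $L_{\bar Z}=\bar\partial\iota+\iota\bar\partial$, those with $L_{\bar Z}\neq0$ are acyclic. The kernel of $L_{\bar Z}$ is given by $k=q=0$, $b=\alpha$, so it equals $R$. Therefore
$$\Psi(s)=\Str_{\cal P}\,e^{-sL_Z-uL_{\bar Z}} .$$
Sum over $k$ and substitute $\alpha=A-(2n-1)$. Q.E.D.
\medskip

{\bf Proposition (2.2)}. {\em We have $\delta(C)<\infty$ and $\lim_{s\to0}s^{2n}\Psi(s)=\nu(C)$. There are a constant $K$, depending only on $n$, and a real polynomial $P$ of degree at most $2n$, depending on $C$, such that}
$$|\Psi(s)-P(1/s)|\leq K(1+\delta(C))\qquad(0<s\leq1).$$

{\em Proof}. {\bf Step 1}. We rewrite Lemma (2.1) in terms of loops in $S$. The Laplacian of the connection $\nabla+i\beta\eta$ is $\Delta^\beta=\Delta_S+2\beta B+\beta^2$. For $\beta=(s-u)/4\tau$ this gives
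$$e^{-a^2/4\tau}\exp\Bigl(-\tau\Delta_S-\frac{s-u}2B\Bigr)=e^{-su/4\tau}e^{-\tau\Delta^\beta}.$$
Insert (2) in Lemma (2.1). Sum and integral can be exchanged, since all terms of a fixed degree $q$ are positive. Then apply Feynman--Kac to $\Delta^\beta$ and use (1). We obtain
\begin{equation}
e^{-ns}\Psi(s)=\frac a{\sinh a}\sum_{j=0}^nc(u)^{n-j}\int_0^\infty w(\tau)e^{-su/4\tau}J_j\Bigl(\tau,\frac{s-u}4\Bigr)d\tau,
\end{equation}
where
$$J_j(\tau,x)=\int\exp\Bigl(\frac{ix}\tau\oint\eta\Bigr)e_j(h)\,d\mu^S_\tau$$
and $\oint\eta$ is the Stratonovich integral along the loop. Since $e_j\geq0$, we have $|J_j(\tau,x)|\leq J_j(\tau,0)$. By Lemma (1.1), {\em the term $j=n$ of (3) has absolute value at most $\delta(C)$}.
\medskip

{\bf Step 2}. We let $u\to0$ in the other terms. Only short loops will contribute. We use the following standard facts about them ([Bis], [Hs, Chapter 7]). Let $F$ be the curvature of $E|_S$, and let $\Theta\in\wedge^2T_yS$ be the L\'evy area of the Euclidean Brownian bridge of duration 1 in $T_yS$. Then, as $\tau\to0$:
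\smallskip

(i) $(4\pi\tau)^{2n-1/2}p_\tau(y,y)\to1$ uniformly in $y$;

(ii) under $\mathbf P_{y,\tau}$, the pair $\tau^{-1}(\oint\eta,\,1-h)$ converges in law to $(d\eta_y(\Theta),F_y(\Theta))$;

(iii) each moment of $\tau^{-1}|1-h|$ is bounded, uniformly in $y$.
\smallskip

At every point $y$ there is an orthonormal basis of $T_yS$ in which $d\eta_y$ is the fixed form $\omega_0=2\sum_{k=1}^{2n-1}dx_{2k-1}\wedge dx_{2k}$ on $\R^{4n-1}$. Choose such bases measurably, and put $Q_j(\Theta)=\int_S\tilde e_j(F_y(\Theta))\,dy$. This is a homogeneous polynomial of degree $2j$ on $\wedge^2\R^{4n-1}$. By (i)--(iii), as $\tau\to0$ and $x'\to x$,
\begin{equation}
\tau^{2n-2j-1/2}J_j(\tau,x')\ \longrightarrow\ f_j(x):=(4\pi)^{1/2-2n}\,\mathbf E\bigl[e^{ix\omega_0(\Theta)}Q_j(\Theta)\bigr].
\end{equation}
Also $\tau^{1+2n-2j}w(\tau)J_j(\tau,0)$ is bounded on $(0,\infty)$.

The curvature annihilates the radial direction, so $F_y(\Theta)$ is singular and $Q_n=0$. Thus $T(S,\tau)=J_n(\tau,0)=o(\tau^{1/2})$. As a heat supertrace on a closed manifold of odd dimension, $T(S,\tau)$ has an asymptotic expansion in odd powers of $\tau^{1/2}$. So it is $O(\tau^{3/2})$, and $\delta(C)<\infty$ by Lemma (1.1).

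For $j<n$, substitute $\tau=su\tau'/4$ in (3) and let $u\to0$. We have $c(u)\sim u^2$, and dominated convergence applies. The result is
\begin{equation}
|e^{-ns}\Psi(s)-G(s)|\leq\delta(C)\qquad(s>0),
\end{equation}
where
$$G(s)=\frac{s/2}{\sinh(s/2)}\sum_{j=0}^{n-1}\frac{\Gamma(2n-2j)}{4\sqrt\pi}\Bigl(\frac4s\Bigr)^{2n-2j}f_j(s/4).$$
Since $Q_0=\vol(S)$ and $\vol(S^{4n-1})=2\pi^{2n}/\Gamma(2n)$, we get $s^{2n}\Psi(s)\to\nu(C)$.
\medskip

{\bf Step 3}. The function $G$ depends on $C$ only through $Q_0,\dots,Q_{n-1}$, and it depends on them linearly. Hence it belongs to a finite-dimensional space ${\cal G}$ of functions which depends only on $n$. The L\'evy area has an exponential moment, so $s^{2n}G(s)$ is real analytic on $\R$ for each $G\in{\cal G}$. Consequently $\|G\|=\sup_{1\leq s\leq2}|G(s)|$ is a norm on ${\cal G}$. Let $P_G(1/s)$ be the polar part of $e^{ns}G(s)$ at $0$. A linear map on a finite-dimensional space is bounded, so
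$$|e^{ns}G(s)-P_G(1/s)|\leq K_1\|G\|\qquad(0<s\leq1)$$
with $K_1$ depending only on $n$.

It remains to bound $\|G\|$. Elements of $R_d$ restrict to eigenfunctions on $S$ with eigenvalue $d(d+4n-2)$. The Ricci curvature of $S$ is positive and its diameter is at most $\pi$. By [LY] and the Bishop--Gromov inequality, its scalar heat trace for $\tau\leq1$ is at most $\tau^{1/2-2n}$ times a constant depending only on $n$. Taking $\tau=(d+1)^{-2}$ gives
\begin{equation}
H(d)\leq K_2(d+1)^{4n-1}
\end{equation}
with $K_2$ depending only on $n$. So $\Psi$ is bounded on $[1,2]$ independently of $C$, and (5) gives $\|G\|\leq K_3+\delta(C)$. Take for $P$ the real part of $P_G$. Q.E.D.

\head{\S 3. cones of small volume}

Let $V=C^*/\C^*$, and let $D=\sum(1-1/m_i)D_i$ be the branch divisor of this orbifold. The pair $(V,D)$ is klt and $-(K_V+D)$ is ample.
\medskip

{\bf Lemma (3.1)}. {\em For given $n$ and $\varepsilon>0$, only finitely many cones of dimension $2n$ have $\nu(C)\geq\varepsilon$.}
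\medskip

{\em Proof}. The orbifold $V$ is K\"ahler--Einstein with Einstein constant $4n$. Suppose that a point of $C^*$ has a stabilizer of order $m$ in $\C^*$. Bishop's inequality at the corresponding point of $V$ ([Bo]) bounds $m\vol(S)$ in terms of $n$. So the stabilizers have bounded order, and ${\cal O}_V(l)$ is an ample line bundle for some $l=l(n,\varepsilon)$.

By effective base point freeness [Ko], there is $d=d(n,\varepsilon)>0$ such that $R_d$ has no common zero on $C^*$. Then $2n$ general elements of $R_d$ form a system of parameters. The ring $R$ is Gorenstein and $\Omega$ has weight $2n$, so the quotient by this system has top degree $2nd-2n$. Hence $R$ is generated in degrees $\leq2nd$. By [Na 2] there are only finitely many conical symplectic varieties of given dimension with generators of bounded degree. Q.E.D.
\medskip

{\bf Lemma (3.2)}. {\em There is $d>0$, depending only on $n$, such that $R_d\neq0$ for every cone.}
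\medskip

{\em Proof}. The pair $(V,D)$ is log Fano with standard coefficients. By boundedness of complements ([Bir, Theorem 1.7]), $\lfloor-l(K_V+D)\rfloor$ has a non-zero section for some $l>0$ depending only on $n$. This section pulls back to a $\C^*$-invariant section $f\,\Omega^{-l}$ of $K_{C^*}^{-l}$, and $f\in R_{2nl}$. Q.E.D.
\medskip

The next lemma says that $H(d)$ is almost a pure power of $d$ as long as the transcendence degree does not change.
\medskip

{\bf Lemma (3.3)}. {\em Let $f_1,\dots,f_\rho\in R_{\leq l}$ be algebraically independent, where $1\leq\rho<2n$. Let $m>l$ be an integer such that all elements of $R_{\leq m-1}$ are algebraic over $\C(f_1,\dots,f_\rho)$. Then there is a number $v>0$ such that
$$v\,(d-\kappa)^\rho\leq H(d)\leq v\,(d+\kappa)^\rho\qquad(\kappa<d<m),$$
where $\kappa$ depends only on $\rho$ and $l$.}
\medskip

{\em Proof}. {\bf Step 1}. We define a polytope. The map $f=(f_1,\dots,f_\rho)$ is a submersion on a dense Zariski open subset of $C^*$, and
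$$\int_{C^*}(1+r^2)^{-2n-1}|\Omega|^2<\infty .$$
By Fubini's theorem we can choose a point $p$ of this open set so that the fiber through $p$ has finite mass for $(1+r^2)^{-2n-1}|\Omega/df_1\wedge\dots\wedge df_\rho|^2$.

Put $z_i=f_i-f_i(p)$. Choose an affine Zariski neighborhood $Y_0\subset C^*$ of $p$ on which $f$ is a submersion, so small that each
$$Y_i=Y_0\cap\{z_1=\dots=z_i=0\}$$
is irreducible. Let $\Omega_i=\Omega/dz_1\wedge\dots\wedge dz_i$ be the induced volume form on $Y_i$. For $0\neq g\in R$ put $g_0=g$. Define successively $\beta_i$ to be the order of $g_{i-1}$ along $Y_i$, and $g_i=(g_{i-1}/z_i^{\beta_i})|_{Y_i}$. Then $\mathrm{val}(g)=(\beta_1,\dots,\beta_\rho)$ is a valuation for the lexicographic order.

If $g$ is algebraic over $\C(f)$, then $dg\wedge dz_1\wedge\dots\wedge dz_\rho=0$. So $g$ is a power series in the $z_i$ near $p$, and $g_\rho$ is a non-zero constant. It follows that $\mathrm{val}$ takes exactly $H(d)$ values on $R_{\leq d}\setminus0$ for $d<m$.

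Let $\Pi\subset\R^\rho$ be the convex hull of the points $\mathrm{val}(g)/d$, where $1\leq d<m$ and $0\neq g\in R_{\leq d}$. Write $L(d)=\#(d\Pi\cap\Z^\rho)$. Clearly $H(d)\leq L(d)$ for $1\leq d<m$.
\medskip

{\bf Step 2}. We show that $L(d)\leq H(d+2\rho l)$ whenever $d\geq1$ and $d+2\rho l<m$. It suffices to find, for each $\beta\in d\Pi\cap\Z^\rho$, an element $h\in R_{\leq d+2\rho l}$ with $\mathrm{val}(h)=\beta$.

Write $\beta/d$ as a rational convex combination of the points defining $\Pi$, and take the corresponding product of powers of functions. This gives an integer $k>0$ and an element $g\in R_{\leq kd}$, algebraic over $\C(f)$, with $\mathrm{val}(g)=k\beta$. We shall construct $h$ as an approximate $k$-th root of $g$.

We use the theorem of Ohsawa and Takegoshi [OT] in the following form. Let $Y$ be a Stein manifold, $\varphi$ a plurisubharmonic function on it, and $z$ a holomorphic function with $dz\neq0$ on $Y'=\{z=0\}$. Let $\omega'$ be a holomorphic top form on $Y'$ with $\int_{Y'}|\omega'|^2e^{-\varphi}<\infty$. Then there is a holomorphic top form $\omega$ on $Y$, equal to $dz\wedge\omega'$ along $Y'$, with $\int_Y|\omega|^2e^{-\varphi}(1+|z|^2)^{-2}<\infty$.

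The functions
$$\varphi_i=(2n+1)\log(1+r^2)+2\sum_{j>i}\log(1+|z_j|^2)$$
are plurisubharmonic. By descending induction we construct holomorphic functions $h_i$ on $Y_i$ with
$$\int_{Y_i}|h_i|^2|g_i|^{-2/k}e^{-\varphi_i}|\Omega_i|^2<\infty .$$
By the choice of $p$ we can take $h_\rho=1$. Given $h_i$, apply the theorem on $Y_{i-1}$ with $z=z_i$ and
$$\varphi=\varphi_i+\frac2k\log|g_{i-1}/z_i^{k\beta_i}| .$$
It yields an extension $\tilde h_i$ of $h_i$, and $h_{i-1}=z_i^{\beta_i}\tilde h_i$ satisfies the required estimate.

Since $|g|=O(r^{kd})$ and $|z_j|=O(r^l)$ at infinity, the function $h=h_0$ satisfies
$$\int_{Y_0}|h|^2(1+r^2)^{-(d+2\rho l+2n+1)}|\Omega|^2<\infty .$$
Being locally square integrable, $h$ extends holomorphically to $C^*$, and then to $C$ by normality. Its homogeneous components are orthogonal on each level set of $r$, so those of degree greater than $d+2\rho l$ vanish. By construction $\mathrm{val}(h)=\beta$.
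\medskip

{\bf Step 3}. The polytope $\Pi$ contains $0$ and the points $\mathrm{val}(z_i)/l$, that is, the standard simplex scaled by $1/l$. So $\kappa_0\Pi$ contains a unit cube for $\kappa_0=\rho l$. Comparing lattice points with translates of this cube, we get
$$\vol(\Pi)(d-\kappa_0)^\rho\leq L(d)\leq\vol(\Pi)(d+\kappa_0)^\rho\qquad(d>\kappa_0).$$
Take $v=\vol(\Pi)$ and $\kappa=3\rho l$. Q.E.D.
\medskip

{\em Proof of Theorem B}. We have already shown that $0<\delta(C)<\infty$. By Lemma (3.1) it is enough to exclude a sequence of cones $C_i=\mathrm{Spec}\,R^i$ with $\delta(C_i)\leq M$ and $\nu(C_i)\to0$. We pass to subsequences freely.

Let $\rho_i(d)$ be the transcendence degree of the field generated by $R^i_{\leq d}$. We may assume that $\rho_i(d)$ is eventually constant in $i$ for each $d$. Let $\rho$ be the largest of these limits, and let it be attained at $d=l$. By Lemma (3.2), $\rho\geq1$.

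If $\rho=2n$, then $\Psi_i(s)\geq(1-e^{-sl})^{-2n}$ for large $i$. This gives $\nu(C_i)\geq l^{-2n}$, contrary to the assumption. So $\rho<2n$. Let $m_i$ be the least $d$ with $\rho_i(d)>\rho$. By the choice of $\rho$ we have $m_i\to\infty$.

Apply Lemma (3.3) to $C_i$ with $m=m_i$. The resulting numbers $v_i$ are bounded, by (6) for $d=\kappa+1$. So we may assume $v_i\to v$. Put
$$N_i(t)=m_i^{-\rho}H_i(\lfloor tm_i\rfloor).$$
Then
\begin{equation}
N_i(t)\to vt^\rho\qquad(0<t<1).
\end{equation}
On the other hand, choose algebraically independent elements $f_1,\dots,f_\rho\in R^i_{\leq l}$ and $g\in R^i_{\leq m_i}$. Counting the monomials $f^\alpha g^k$ with $|\alpha|\leq tm_i/2l$ and $k\leq t/2$ gives
\begin{equation}
N_i(t)\geq\frac{t^{\rho+1}}{2(2l)^\rho\rho!}\qquad(t>0).
\end{equation}

By Proposition (2.2) there are polynomials $P_i$ of degree at most $2n$ such that, for each fixed $x>0$,
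$$\int_{[0,\infty)} e^{-xt}dN_i(t)=m_i^{-\rho}\Psi_i(x/m_i)=P_i(1/x)+O(m_i^{-\rho}).$$
The error tends to zero because $\rho\geq1$. Fix a norm on the polynomials of degree at most $2n$ and put $\lambda_i=\max(1,\|P_i\|)$. We may assume that $P_i/\lambda_i$ converges to a polynomial $\sum c_ky^k$. By the continuity theorem for Laplace transforms ([Fe, XIII.1]),
$$N_i(t)/\lambda_i\ \longrightarrow\ N(t):=\sum c_kt^k/k!\qquad\mbox{for all }t>0 .$$

If $\lambda_i\to\infty$, then the polynomial $N$ is non-zero by our normalization, but it vanishes on $(0,1)$ by (7). This is impossible, so we may assume $\lambda_i\to\lambda<\infty$. Now (7) shows that $\lambda N(t)=vt^\rho$ on $(0,1)$, hence for all $t$. For large $t$ this contradicts (8). Q.E.D.

\head{\S 4. global case}

Let $X$ be a projective symplectic variety of dimension $2n$, with smooth locus $U$ and singular locus $\Sigma$. By [EGZ], the first Chern class of an ample line bundle contains a positive current with bounded local potentials which is a Ricci-flat K\"ahler metric $g$ on $U$. We need three known properties of $g$.
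\smallskip

(a) Every holomorphic form on $U$ is parallel ([GGK, Theorem A]). In particular $\sigma$ is parallel, and $T(U,t)$ is defined.
\smallskip

(b) The metric completion of $U$ is a non-collapsed $RCD(0,4n)$ space homeomorphic to $X$, and $\Sigma$ has Hausdorff dimension at most $4n-4$. The $RCD$ property is [GSS, Theorem 1.1]. The other assertions are deduced in [Sz, \S4] from this property and from the fact that $g$ is a K\"ahler current, for which see [C+].
\smallskip

(c) At an isolated singular point $x$, the metric is conical. This means that, under a diffeomorphism of punctured neighborhoods, $g$ and the complex structure differ from those of $C_x$ by $O(r^\epsilon)$ for some $\epsilon>0$, with the corresponding bounds on derivatives. Zhang [Zh] proves this for every isolated log terminal singularity for which the two cones of the stable degeneration coincide and have a smooth link. As recalled in \S 1, this hypothesis holds here.
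\smallskip

From (b) we use the following standard consequences. A ball of radius $\varepsilon$ has volume $O(\varepsilon^{4n})$. For fixed $t$, the heat kernel of $X$ is bounded and Lipschitz, and has bounded Laplacian. For each ball $B(y,\varepsilon)$ with $\varepsilon\leq1$ there is a function $0\leq\theta\leq1$, equal to 1 on this ball and supported in $B(y,2\varepsilon)$, with $\varepsilon|\nabla\theta|+\varepsilon^2|\Delta\theta|\leq K$ ([MN, Lemma 3.1]). In this section $K$ denotes constants which are independent of the balls.
\medskip

{\bf Lemma (4.1)}. {\em $T(U,t)=\chi({\cal O}_X)\leq2^{2n-1}$ for all $t>0$.}
\medskip

{\em Proof}. {\bf Step 1}. We construct cut-off functions. By (b), $\Sigma$ can be covered by finitely many balls $B(y_i,\varepsilon_i)$, $y_i\in\Sigma$, with $\sum\varepsilon_i^{4n-3}$ arbitrarily small. Take the functions $\theta_i$ above, and put $B_i=B(y_i,2\varepsilon_i)$ and $\zeta=1-\max\theta_i$. Then $\zeta$ is Lipschitz with compact support in $U$, and
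\begin{equation}
|\nabla\zeta|\leq K\max_i\varepsilon_i^{-1}1_{B_i},\qquad \Delta\zeta\geq-K\sum_i\varepsilon_i^{-2}1_{B_i}.
\end{equation}
The second inequality holds in the sense of distributions; recall that $\Delta$ is the non-negative Laplacian. As $\sum\varepsilon_i^{4n-3}\to0$, we have $\zeta\to1$ on $U$ and $\int|\nabla\zeta|^2\to0$.

In particular $\Sigma$ has capacity zero, so $U$ and $X$ have the same heat kernel $p_t$. It is bounded, and it dominates the heat kernel of $\nabla^*\nabla$ on $\wedge E$. Hence $e^{-t\nabla^*\nabla}$ is of trace class, its eigensections are bounded, and $T(U,t)$ is its supertrace.
\medskip

{\bf Step 2}. Let $\psi$ be an eigensection of $\nabla^*\nabla$ with eigenvalue $\lambda$, and put $\phi=(\bar\partial+\bar\partial^*)\psi$. We show that $\phi$ is bounded. For a Lipschitz function $\theta$ on $X$ we have
\begin{equation}
\int|\nabla(\theta\psi)|^2=\lambda\int\theta^2|\psi|^2+\int|\nabla\theta|^2|\psi|^2 .
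\end{equation}
Since $\psi$ is bounded, this gives $\int_{B(y,\varepsilon)}|\nabla\psi|^2\leq K\varepsilon^{4n-2}$ for all small balls. By the Schwarz inequality, the function $f=(1+|\phi|^2)^{1/2}$ satisfies
\begin{equation}
\int_{B(y,\varepsilon)}f\leq K\varepsilon^{4n-1}.
\end{equation}
On $U$ we have $\nabla^*\nabla\phi=\lambda\phi$, and hence $\Delta f\leq\lambda f$ by Kato's inequality.

Fix $t>0$ and $y\in U$, and write $p=p_t(y,\cdot)$. By (9) and (11),
$$\int\zeta\,(p\Delta f-f\Delta p)=\int\langle\nabla\zeta,\nabla(fp)\rangle-2\int f\langle\nabla\zeta,\nabla p\rangle\ \geq\ -K\sum\varepsilon_i^{4n-3}.$$
Use $\Delta f\leq\lambda f$ and let $\zeta\to1$. We get $\int f\Delta p\leq\lambda\int fp$. This means that $e^{\lambda t}\int p_t(y,\cdot)f$ is non-decreasing in $t$. Therefore $f(y)\leq e^\lambda\int p_1(y,\cdot)f$, and $\phi$ is bounded.
\medskip

{\bf Step 3}. The identity (10) also holds for $\phi$ and $\theta=\zeta$, because $\zeta$ has compact support in $U$. Since $\phi$ is bounded, $\int|\nabla(\zeta\phi)|^2$ stays bounded as $\zeta\to1$. So $\phi$ lies in the form domain of the Friedrichs extension and belongs to its $\lambda$-eigenspace.

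For $\lambda>0$ the operator $\bar\partial+\bar\partial^*$ therefore identifies the even and odd parts of this eigenspace, since its square is $\lambda/2$. Only the kernel contributes to the supertrace, and the kernel consists of the parallel $(0,q)$-forms. By (a) these are the conjugates of the holomorphic $q$-forms on $U$. Such forms extend to a resolution ([GKKP]), and $X$ has rational singularities. By Hodge symmetry on the resolution, they form a space of dimension $h^q({\cal O}_X)$. Hence $T(U,t)=\chi({\cal O}_X)$. This number is at most the rank $2^{2n-1}$ of the even part of $\wedge E$. Q.E.D.
\medskip

{\em Proof of Theorem A}. Fix $k>1$. For each isolated singular point $x$ let $N_x=\{1/k<r<k\}\subset C_x$. Let $N_{x,t}\subset U$ be the image of $\{\sqrt t/k<r<k\sqrt t\}$ under the diffeomorphism in (c). For small $t$ these open sets are disjoint, so Lemma (4.1) gives
$$\sum_xT(N_{x,t},t)\leq T(U,t)=\chi({\cal O}_X).$$

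By (c), the K\"ahler manifolds $(N_{x,t},t^{-1}g)$ converge smoothly, up to the boundary, to $N_x$ as $t\to0$. By the min-max principle, the ratios of corresponding Dirichlet eigenvalues of $1+\nabla^*\nabla$ on $\wedge^qE$ tend to 1 uniformly. Hence $T(N_{x,t},t)\to T(N_x,1)$, and
$$\sum_xT(N_x,1)\leq\chi({\cal O}_X).$$
Every loop in $C_x^*$ lies in $N_x$ for large $k$. So $T(N_x,1)$ increases to $\delta(C_x)$ as $k\to\infty$. Q.E.D.

\head{References}
{\small
\begin{description}
\item[{[BGL]}] B. Bakker, H. Guenancia, C. Lehn, Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties, Invent. Math. 228 (2022).
\item[{[BD]}] A. Barns-Graham, N. Dorey, A superconformal index for hyperK\"ahler cones, arXiv:1812.04565.
\item[{[Be]}] A. Beauville, Symplectic singularities, Invent. Math. 139 (2000).
\item[{[B+]}] G. Bellamy, C. Bonnaf\'e, B. Fu, D. Juteau, P. Levy, E. Sommers, A new family of isolated symplectic singularities with trivial local fundamental group, Proc. London Math. Soc. 126 (2023).
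\item[{[Bir]}] C. Birkar, Anti-pluricanonical systems on Fano varieties, Ann. of Math. 190 (2019).
\item[{[BCHM]}] C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\item[{[Bis]}] J.-M. Bismut, The Atiyah--Singer theorems: a probabilistic approach I, J. Funct. Anal. 57 (1984).
\item[{[Bo]}] J. Borzellino, Orbifolds of maximal diameter, Indiana Univ. Math. J. 42 (1993).
\item[{[BG]}] C. Boyer, K. Galicki, Sasakian Geometry, Oxford Univ. Press, 2008.
\item[{[Ch]}] J. Cheeger, Spectral geometry of singular Riemannian spaces, J. Differential Geom. 18 (1983).
\item[{[C+]}] Y. Chen, S.-K. Chiu, M. Hallgren, G. Sz\'ekelyhidi, T. D. T\^o, V. Tosatti, On K\"ahler--Einstein currents, preprint (2025).
\item[{[E+]}] P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi, Boundedness of some fibered K-trivial varieties, arXiv:2507.00973.
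\item[{[EGZ]}] P. Eyssidieux, V. Guedj, A. Zeriahi, Singular K\"ahler--Einstein metrics, J. Amer. Math. Soc. 22 (2009).
\item[{[Fe]}] W. Feller, An Introduction to Probability Theory and Its Applications II, 2nd ed., Wiley, 1971.
\item[{[Fl]}] H. Flenner, Divisorenklassengruppen quasihomogener Singularit\"aten, J. Reine Angew. Math. 328 (1981).
\item[{[FM]}] L. Fu, G. Menet, On the Betti numbers of compact holomorphic symplectic orbifolds of dimension four, arXiv:2001.06643.
\item[{[Ga]}] S. Gallot, \'Equations diff\'erentielles caract\'eristiques de la sph\`ere, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\item[{[GGK]}] D. Greb, H. Guenancia, S. Kebekus, Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups, Geom. Topol. 23 (2019).
\item[{[GKKP]}] D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, Differential forms on log canonical spaces, Publ. Math. IH\'ES 114 (2011).
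\item[{[G\"u]}] B. G\"uneysu, On generalized Schr\"odinger semigroups, J. Funct. Anal. 262 (2012).
\item[{[GSS]}] B. Guo, J. Song, J. Sturm, Ricci entropy, RCD structures and K\"ahler spaces, arXiv:2609.28986.
\item[{[Hs]}] E. P. Hsu, Stochastic Analysis on Manifolds, Amer. Math. Soc., 2002.
\item[{[Ji]}] C. Jiang, Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds, J. Algebraic Geom. 32 (2023).
\item[{[Ko]}] J. Koll\'ar, Effective base point freeness, Math. Ann. 296 (1993).
\item[{[LM]}] R. Lazarsfeld, M. Musta\c t\u a, Convex bodies associated to linear series, Ann. Sci. \'Ecole Norm. Sup. 42 (2009).
\item[{[LY]}] P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986).
\item[{[MN]}] A. Mondino, A. Naber, Structure theory of metric measure spaces with lower Ricci curvature bounds, J. Eur. Math. Soc. 21 (2019).
\item[{[Na 1]}] Y. Namikawa, A note on symplectic singularities, arXiv preprint (2001).
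\item[{[Na 2]}] Y. Namikawa, A finiteness theorem on symplectic singularities, Compositio Math. 152 (2016).
\item[{[Na 3]}] Y. Namikawa, A remark on isolated symplectic singularities with trivial local fundamental group, arXiv preprint (2023).
\item[{[NO]}] Y. Namikawa, Y. Odaka, Canonical torus action on symplectic singularities, arXiv preprint (2025).
\item[{[NS]}] Y. Nitta, K. Sekiya, Uniqueness of Sasaki--Einstein metrics, Tohoku Math. J. 64 (2012).
\item[{[Od]}] Y. Odaka, Symplectic singularity as hyperK\"ahler cone, arXiv:2610.35510.
\item[{[OT]}] T. Ohsawa, K. Takegoshi, On the extension of $L^2$ holomorphic functions, Math. Z. 195 (1987).
\item[{[Sz]}] G. Sz\'ekelyhidi, Singular K\"ahler--Einstein metrics and RCD spaces, arXiv:2408.10747.
\item[{[XZ]}] C. Xu, Z. Zhuang, Stable degeneration, non-degenerate forms, and Kaledin's conjecture, with an appendix by H. Guenancia, arXiv:2606.02401.
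\item[{[Zh]}] J. Zhang, On polynomial convergence to tangent cones for singular K\"ahler--Einstein metrics, arXiv:2407.07382.
\end{description}}

\end{document}
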